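# Amenability of gauge groups: a solution of the Carey–Grundling problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $K$ be a non-abelian compact connected Lie group and $X$ a compact manifold. We prove that the gauge groups $C^\infty(X,K)$, $C^k(X,K)$ for $k\ge1$, and $H^s(X,K)$ for $s>\dim X/2$ are amenable if and only if $\dim X\le2$. In higher dimensions they are not skew-amenable either. The group $C(X,K)$ is amenable for every compact space $X$. Together these results answer the question of Carey and Grundling in every case.

## 1. Introduction

A bounded function $\Phi$ on a topological group is *right uniformly continuous* if $\sup_g|\Phi(vg)-\Phi(g)|\to0$ as $v\to1$. It is *left uniformly continuous* if the same holds with $gv$ in place of $vg$. The group is *amenable* if the first class of functions carries a left-invariant mean, and *skew-amenable* if the second does.

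Carey and Grundling [CG] asked whether $C^k(X,SU(n))$, $C^\infty(X,SU(n))$ and $H^k(X,SU(n))$ are amenable in their natural topologies. A positive answer would give a gauge-invariant state for every continuous gauge action on a unital C\*-algebra. The best previous results are the following.

- Carey and Grundling proved amenability in a much coarser weak topology.
- Groups of continuous paths and loops are amenable, by work of Malliavin and Malliavin [MM]; see [P1].
- Pestov proved that groups of $H^1$ paths and loops are skew-amenable [P1] and amenable [P2]. He asked whether all gauge groups are skew-amenable [P1, Question 2].
- Alekseev, Schmidt and Thom [AST] extended the $C^0$ result to one-dimensional noncommutative CW-complexes. They singled out $C([0,1]^2,U(n))$ as an open case.

To my knowledge, no non-abelian case had been decided when $\dim X\ge2$, nor had the case of smooth loops.

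Throughout, $K$ is a compact connected Lie group. Consider a smooth principal $K$-bundle over a compact $d$-dimensional manifold, possibly with boundary. Let $\mathcal G^k$ ($0\le k\le\infty$) and $\mathcal H^s$ (real $s>d/2$) be its groups of gauge transformations of class $C^k$ and $H^s$.

**Theorem 1.**

(a) *If $d\ge3$ and $K$ is non-abelian, the groups $\mathcal G^k$ ($1\le k\le\infty$) and $\mathcal H^s$ are neither amenable nor skew-amenable.*

(b) *If $d\le2$, all the groups $\mathcal G^k$ and $\mathcal H^s$ are amenable, and $\mathcal G^\infty$ is also skew-amenable.*

(c) *For every compact Hausdorff space $X$, the group $C(X,K)$ is amenable in the uniform topology.*

Part (a) also answers Pestov's question negatively, and (c) settles the case raised in [AST]. We do not decide skew-amenability for finite positive smoothness when $d\le2$.

Part (a) follows from a statement about connections on the cube $I=[0,1]^3$. Let $\mathfrak k$ be the Lie algebra of $K$ and suppose $\mathfrak g=[\mathfrak k,\mathfrak k]\ne0$. Give $\mathfrak g$ the negative of its Killing form. An orthonormal basis $(\tau_p)$ then satisfies $\sum_p|[\tau_p,y]|^2=|y|^2$.

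Put $E=\mathfrak g^3$. For $f:I\to K$, let $A_f$ be the $\mathfrak g$-component of $(\nabla f)f^{-1}$. The gauge action on $L^2(I,E)$ is $f\cdot A=\mathrm{Ad}_fA+A_f$. For $\nu=(i,p)$ put $\eta_\nu(x)=x_i\tau_p$ and $b_\nu=\nabla\eta_\nu\in E$.

**Theorem 2.** *There are a bounded map $F:L^2(I,E)\to E$ and constants $\Lambda,t_0,c>0$ such that, for all $A,A'$ and all $\eta\in(C^0\cap H^1)(I,\mathfrak k)$,*
$$|F(A)-F(A')|\le\Lambda\|A-A'\|_2,\qquad |F(\exp\eta\cdot A)-F(A)|\le\Lambda\|\eta\|_{H^1},\tag{1}$$
$$\sum_\nu\big\langle F(\exp(t_0\eta_\nu)\cdot A)-F(A),\,b_\nu\big\rangle\ge c.\tag{2}$$

*Proof of Theorem 1(a).* Embed $I$ affinely in a chart over which the bundle is trivial. Restriction maps each group in (a) continuously to $(C^0\cap H^1)(I,K)$. For $\mathcal H^s$ this follows from the trace theorem, since $s-(d-3)/2>3/2$.

Put $\Phi(g)=F(A_{g|I})$. We have $A_{gv}=A_g+\mathrm{Ad}_gA_v$ and $A_{vg}=v\cdot A_g$. By (1), $\Phi$ is both left and right uniformly continuous. Each $\exp(t_0\eta_\nu)$ extends to a smooth gauge transformation, by cutting off $\eta_\nu$. A left-invariant mean applied to (2) would give $0\ge c$. ∎

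**Methods.** The dimension enters through the existence of non-constant positive superharmonic functions in momentum space. The same dichotomy underlies the Mermin–Wagner theorem [MW] and the recurrence criterion for amenability of [JNS]. Section 2 uses a Bellman function argument in the style of [NTV]. Section 3 combines a logarithmic cutoff with a paraproduct [B]. Section 4 uses the shifted grids familiar from dimension theory. The three sections are independent and have separate notation.

## 2. Proof of Theorem 2

The average of $A$ satisfies (2), but it is unbounded. We therefore average one scale at a time. At each step we add a quadratic "current", which has positive drift of its own, and then normalize.

Fix a large integer $N$ and put
$$\epsilon=N^{-1},\qquad T=N^{18},\qquad R=N^{19},\qquad M=N^{21}.$$
Constants $C$, and those in $O(\cdot)$ and $\asymp$, depend only on $\mathfrak g$. Constants $C_N$ may also depend on $N$. No constant depends on the number of scales.

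For a function $h$ on $I$, write $\bar h=\int_Ih$, and let $\Pi h$ be its orthogonal projection onto the affine functions. Let $|h|_*$ be the maximum of $|\int_Iph|$ over monomials $p$ of degree at most 2. We write $O_*$ for bounds in this seminorm. Note that $\|\Pi h\|_2\le C|h|_*$.

Brackets with $\mathfrak g$-valued functions act componentwise. For $\ell\in\mathfrak g^{3\times3}$ and $v\in E$, define $\ell\bullet v\in E$ by $(\ell\bullet v)_i=\sum_l[\ell_{il},v_l]$.

### 2.1. The current

Write $\langle\xi\rangle=(1+|\xi|^2)^{1/2}$, and put $m(\xi)=\langle\xi\rangle^{-2/3}\langle\xi/T\rangle^{-2}$ on $\mathbb R^3$. Direct computation gives
$$\begin{gathered}\langle\xi\rangle^{-8/3}\le m\le T^2\langle\xi\rangle^{-8/3},\qquad m\le T^{4/3}\langle\xi\rangle^{-2},\\ |\nabla m|\le Cm^{1/2}\langle\xi\rangle^{-4/3},\qquad|\nabla^2m|\le C\langle\xi\rangle^{-8/3}.\end{gathered}\tag{3}$$
In dimension three, $-\Delta\langle\xi\rangle^{-2/3}\ge\frac29\langle\xi\rangle^{-8/3}$. Hence
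$$-\Delta m\ge\tfrac19\langle\xi\rangle^{-8/3}-CT^{-8/3}.\tag{4}$$
Indeed, derivatives of the second factor of $m$ contribute $O(T^{-2}\langle\xi\rangle^{-2/3})$. This proves (4) when $\langle\xi\rangle/T$ is below a small absolute constant. Elsewhere (4) follows from (3).

A *field* is a function $Y=(Y',Y'')\in L^2(I,E\oplus\mathfrak g^{3\times3})$, extended by zero to $\mathbb R^3$. Using the unitary Fourier transform, put
$$\|Y\|_+^2=\int m|\hat Y|^2,\qquad\|Y\|_-^2=\int\langle\xi\rangle^{-8/3}|\hat Y|^2.$$
Then $\|Y\|_-\le\|Y\|_+\le\min(T\|Y\|_-,\|Y\|_2)$ and $|Y|_*\le C\|Y\|_-$. Both weights satisfy $w(\xi)\le C\langle\xi-\zeta\rangle^3w(\zeta)$. So multiplication of fields by a fixed polynomial, smoothly cut off outside $I$, is bounded in both norms uniformly in $N$.

Let $\mathsf M$ be the Fourier multiplier with symbol $m$. The commutator $V_i=[x_i,\mathsf M]$ is a real skew-adjoint operator with symbol $\sqrt{-1}\,\partial_im$. The operator $W_{ij}=[x_j,V_i]$ has symbol $-\partial_i\partial_jm$. Define $S=S(Y)\in L^1(I,E)$ and $L(Y)\in\mathfrak g^{3\times3}$ by
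$$S(Y)_i=\sum_l[V_iY_l,Y_l],\qquad L(Y)_{il}=\int_IV_iY'_l.$$
The first sum runs over all twelve components of $Y$. Write $dS_Y$ for the derivative of $S$ at $Y$.

**Lemma 3.** *Let $\eta:I\to\mathfrak g$ be affine and $n=|\nabla\eta|$.*

(i) *$|dS_Y(Z)|_*\le C\|Y\|_-\|Z\|_+$. In particular $|S|_*\le C\|Y\|_-\|Y\|_+$.*

(ii) *In the direction $[\eta,Y]$, the derivative of $\|Y\|_+^2$ is $-\langle\bar S,\nabla\eta\rangle$, and that of $\|Y\|_-^2$ is $O(n\|Y\|_-^2)$.*

(iii) *The function $\Gamma_\eta=dS_Y([\eta,Y])-[\eta,S]$ is $O_*(n\|Y\|_-^2)$. The numbers $H_\nu=\langle\bar\Gamma_{\eta_\nu},b_\nu\rangle$ satisfy*
$$\sum_\nu H_\nu\ge\tfrac19\|Y\|_-^2-CT^{-8/3}\|Y\|_2^2.$$

(iv) *$|L(Y)|\le C\|Y\|_-$, and $L$ vanishes on fields constant on $I$. For constant $v\in E$ we have $\overline{dS_Y(v,0)}=2L(Y)\bullet v$.*

*Proof.* Invariance of the inner product gives, for $\mathfrak g$-valued $\phi$,
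$$\sum_l\int\langle[V_iZ_l,Y_l],\phi\rangle=-\langle V_iZ,[\phi,Y]\rangle_{L^2}.$$
For a fixed polynomial $\phi$, (3) bounds this both by $C\|Z\|_+\|Y\|_-$ and by $C\|Z\|_-\|Y\|_+$. This proves (i).

Constant $\eta$ contributes nothing in (ii) and (iii), so let $\eta=x_j\tau$. Since $\mathrm{ad}_\tau$ is skew-adjoint,
$$2\langle\mathsf MY,x_j[\tau,Y]\rangle=\langle V_jY,[\tau,Y]\rangle=-\langle\bar S_j,\tau\rangle.$$
The same computation with the weight $\langle\xi\rangle^{-8/3}$ completes (ii).

The Jacobi identity gives
$$\int\langle(\Gamma_\eta)_i,\phi\rangle=\langle W_{ij}[\tau,Y],[\phi,Y]\rangle_{L^2}.$$
Thus $\sum_\nu H_\nu=\int(-\Delta m)|\hat Y|^2$, and (iii) follows from (3) and (4). Finally, (iv) follows from the skew-adjointness of $V_i$ and the bound $\|V_i1_I\|_{H^{4/3}}\le C$. ∎

### 2.2. Merging states

A *state* is a triple $\mathbf s=(J,\ell,a)$, where $J:I\to E$ is affine, $\ell\in\mathfrak g^{3\times3}$ and $a\ge0$. We write $D=1+a$. All our states will satisfy
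$$a\le R^2,\qquad\|J\|_2\le CR\sqrt a,\qquad D|\ell|^2\le Ca.\tag{5}$$
Informally, $J$ is the renormalized connection and $D$ measures its drift. The variable $\ell$ records a first-order error that is cancelled at the next scale.

Divide $I$ into $M^3$ cubes $Q=x_Q+I/M$, and write $\operatorname{avg}$ for the average over them. Given states $\mathbf s_Q$, put
$$\bar a=\operatorname{avg}a_Q,\qquad\bar D=1+\bar a,\qquad\alpha=\bar a/\bar D,$$
$$Y(x_Q+y/M)=\bar D^{-1}\big(MT^{-1}J_Q(y),\;N\ell_Q\big),$$
$$u^2=\|Y\|_-^2+\epsilon\alpha,\qquad\psi=\big(1+R^{-2}\|Y\|_+^2\big)^{-1},\qquad G=\overline{Y''}\bullet\overline{Y'}.$$
Their *merge* is the state defined by
$$\tilde J=\psi\,\big(TY'+S(Y)-2\epsilon G\big),\qquad J=\Pi\tilde J,\qquad\ell=\frac{L(Y)}{\sqrt{1+u^2}},\qquad a=\psi u^2.$$
Merging is smooth and commutes with the adjoint action of constant elements of $K$.

Put $\mu=\sqrt{a/D}$. Since $1\le\psi^{-1}\le1+\epsilon^2u^2$, we have
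$$\mu\asymp\min(1,u)\asymp\min(1,\sqrt a),\qquad\alpha\le CN\mu^2,\qquad\psi(1+u^2)\ge\max(1,a),\tag{6}$$
$$\psi^{1/2}\|Y\|_-\le\sqrt a,\qquad\psi^{1/2}\|Y\|_+\le\min(R,T\sqrt a)\le CR\mu.\tag{7}$$
Also $u^2\le\|Y\|_+^2+1\le R^2/\psi$, so $a\le R^2$. By Lemma 3(i),
$$\psi S=O_*(R\sqrt a),\qquad\tilde J=\psi S+O_*(T\sqrt a).\tag{8}$$
By Lemma 3(iv), $|\ell|\le C\mu$. So every merge satisfies (5), with a constant independent of its inputs. If the inputs satisfy (5), then also
$$\|Y\|_2^2\le CN^{44}\alpha.\tag{9}$$

### 2.3. The one-step estimate

Suppose a state moves with velocity $\dot{\mathbf s}$. We compare this with the rotation generated by an affine function $\eta:I\to\mathfrak g$, called the *reference*. Define
$$h=\dot J-[\eta,J],\qquad e=\bar h-2T^{-1}\ell\bullet\bar h,\qquad\lambda=\dot\ell-[\bar\eta,\ell],$$
$$z^2=R^{-2}\|h-\bar h\|_2^2+|\lambda|^2+\dot a^2/D,\qquad B=|e|^2/D+\epsilon z^2.$$
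For a fixed state, $\sqrt B$ is a seminorm of $(\dot{\mathbf s},\eta)$.

Now let states $\mathbf s_Q$ satisfying (5) move with arbitrary velocities. Give their merge the reference $\eta$, and put $n=|\nabla\eta|$. Let $h_Q,e_Q,\lambda_Q,z_Q,B_Q$ be the quantities above for the velocity $M\dot{\mathbf s}_Q$ and the reference $y\mapsto M\eta(x_Q+y/M)$. Put
$$v=\bar D^{-1}\operatorname{avg}e_Q,\qquad B^\circ=\bar D^{-1}\operatorname{avg}B_Q,$$
$$\omega^2=B^\circ-\frac{|v|^2}{D}=\bar D^{-1}\operatorname{avg}\Big(\frac{|e_Q-D_Qv|^2}{D_Q}+\epsilon z_Q^2\Big)+\mu^2|v|^2,\tag{10}$$
and $\Omega=\omega+\sqrt a\,n$.

**Lemma 4.** *If $N$ is large, then*
$$e=v+\psi\bar\Gamma_\eta+\psi^2R^{-2}\langle\bar S,\nabla\eta\rangle\bar S+O(\epsilon\sqrt a\,\Omega),\tag{11}$$
$$B\le B^\circ-\omega^2/4+Can^2.\tag{12}$$

*Proof.* **Step 1: consequences of (10).** Let $\theta=\dot{\bar D}/\bar D$. By (6), (10) and Cauchy–Schwarz,
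$$\mu|v|\le\omega,\quad\alpha|v|^2\le CN\omega^2,\quad\bar D^{-1}\operatorname{avg}z_Q^2\le N\omega^2,\quad|\theta|\le\sqrt N\,\omega/M.\tag{13}$$
Let $r$ be the step function with values $r_Q=(\bar h_Q-v)/\bar D$. We have
$$(1-2T^{-1}\ell_Q\bullet)(\bar h_Q-v)=(e_Q-D_Qv)+a_Qv+2T^{-1}\ell_Q\bullet v.$$
The operator on the left is $1+O(T^{-1})$. Hence (5), (10) and (13) give
$$\bar D\operatorname{avg}\big(|r_Q|^2/D_Q\big)\le C(\omega^2+\alpha|v|^2)\le CN\omega^2.$$
Using Cauchy–Schwarz, (5) and (6), we deduce
$$\|r\|_1^2\le CN\omega^2,\qquad\|r\|_2^2\le CR^2N\omega^2,\qquad|\operatorname{avg}\ell_Q\bullet r_Q|\le CN\sqrt a\,\omega.\tag{14}$$
Splitting the Fourier integral at $|\xi|=N^{12}$ gives
$$\|r\|_+^2\le CN^{28}\|r\|_1^2+N^{-8}\|r\|_2^2\le CN^{31}\omega^2.\tag{15}$$

**Step 2: the velocity of $Y$.** Put $Z=\dot Y-[\eta,Y]$. We claim that
$$Z=(v/T,0)+Z_1,\qquad\psi^{1/2}\|Z_1\|_+\le C\epsilon\Omega.\tag{16}$$
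Let $c_Q$ be the centre of $Q$. On $Q$ we have
$$Z_1=\Big(\frac{r_Q-\alpha v}{T}+\frac{h_Q-\bar h_Q}{T\bar D},\;\;\frac{N\lambda_Q}{M\bar D}-[\eta-\eta(c_Q),Y'']\Big)-\theta Y.$$
We bound the terms in turn.

- The terms containing $r_Q$, $\alpha v$ and $\lambda_Q$ are $O(\epsilon\omega)$ in $\|\cdot\|_+$, by (13) and (15).
- The term containing $h_Q-\bar h_Q$ has $L^2$ norm at most $N^{3/2}\omega$ and mean zero on every $Q$. By Poincaré's inequality, its $H^{-1}$ norm is at most $CN^{3/2}\omega/M$. By (3), $\|\cdot\|_+\le T^{2/3}\|\cdot\|_{H^{-1}}$, so this term is $O(\epsilon\omega)$.
- Since $\|Y''\|_2\le CN\sqrt\alpha$, the bracket has $L^2$ norm at most $CN\sqrt\alpha\,n/M\le C\epsilon\sqrt a\,n$.
- Finally, $\psi^{1/2}\|\theta Y\|_+\le R|\theta|\le\epsilon\omega$.

This proves (16). Together with Lemma 3(ii), (7), (8) and (13), it gives
$$\dot\psi/\psi=\psi R^{-2}\langle\bar S,\nabla\eta\rangle+O(\epsilon\Omega/R)=O(\Omega/R).\tag{17}$$
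Since $\sqrt a\,|v|\le\sqrt D\,\omega$ and $|\dot\alpha|\le|\theta|$, it also gives
$$\psi\,\Big|\frac{d}{dt}u^2\Big|\le C\big(an+\sqrt a\,|v|+\sqrt a\,\Omega+|\theta|\big)\le C\sqrt D\,\Omega.\tag{18}$$

**Step 3: proof of (11).** The function $\tilde h=\dot{\tilde J}-[\eta,\tilde J]$ is the sum of the four left-hand sides below. By (7), (8), (16), (17) and Lemma 3(i),
$$\begin{aligned}(\dot\psi/\psi)\tilde J&=\psi^2R^{-2}\langle\bar S,\nabla\eta\rangle S+O_*(\epsilon\sqrt a\,\Omega),\\ \psi TZ'&=\psi v+O_*(T\Omega),\\ \psi\big(\Gamma_\eta+dS_Y(Z)\big)&=\psi\Gamma_\eta+\psi T^{-1}dS_Y(v,0)+O_*(\epsilon\sqrt a\,\Omega),\\ -2\epsilon\psi(\dot G-[\eta,G])&=-2\epsilon\psi T^{-1}\overline{Y''}\bullet v+O_*(\epsilon\sqrt a\,\Omega).\end{aligned}\tag{19}$$
We need the mean of the second line more precisely. From $\bar h_Q=e_Q+2T^{-1}\ell_Q\bullet\bar h_Q$ we obtain
$$T\overline{Z'}=v+2\epsilon T^{-1}\overline{Y''}\bullet v+2T^{-1}\operatorname{avg}\ell_Q\bullet r_Q-\theta T\overline{Y'}.$$
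After multiplication by $\psi$, the last two terms are $O(\epsilon\sqrt a\,\omega)$, by (13) and (14). The second term cancels the main term in the last line of (19).

Put $\mathbf m=\psi\bar\Gamma_\eta+\psi^2R^{-2}\langle\bar S,\nabla\eta\rangle\bar S$. Then $\mathbf m=O(an)$ by Lemma 3(iii) and (8). Since $\eta$ is affine, $h$ and $\tilde h$ have the same mean. Lemma 3(iv) now yields
$$\bar h=\psi v+2T^{-1}\psi L(Y)\bullet v+\mathbf m+O(\epsilon\sqrt a\,\Omega).$$
By (7), $1-\psi=\psi R^{-2}\|Y\|_+^2\le C\epsilon\sqrt a\,\mu$. Also $|\psi L(Y)-\ell|\le C\sqrt a\,\mu$, because the left side is $O(u^3)$ for $u\le1$ and $O(\sqrt a)$ for $u\ge1$. Since $\mu|v|\le\omega$, it follows that
$$\bar h=v+2T^{-1}\ell\bullet v+\mathbf m+O(\epsilon\sqrt a\,\Omega).$$
Apply $1-2T^{-1}\ell\bullet$, and use $|\ell|^2|v|\le C\sqrt a\,\omega$ and $an\le\sqrt a\,\Omega$. This gives (11).

**Step 4: the bound $z\le C\Omega$.** By (19) and $\sqrt a\,|v|\le\sqrt D\,\omega\le CR\omega$, we have $\tilde h=\psi v+O_*(R\Omega)$. Moreover,
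$$h=\Pi\tilde h+\Pi[\eta-\bar\eta,\tilde J]-[\eta-\bar\eta,J].$$
By (8), the last two terms have $L^2$ norm $O(R\sqrt a\,n)$. Thus $\|h-\bar h\|_2\le CR\Omega$.

Next, (17), (18) and $a\le R^2$ give $|\dot a|\le C\sqrt D\,\Omega$. Finally, since $L$ vanishes on constants,
$$\lambda=\frac{L([\eta-\bar\eta,Y]+Z_1)}{(1+u^2)^{1/2}}-\frac{L(Y)}{2(1+u^2)^{3/2}}\,\frac{d}{dt}u^2.$$
Both terms are $O(\Omega)$, by (16), (18) and the last inequality of (6).

**Step 5: proof of (12).** By (11), $|e|\le|v|+\sqrt a\,y$ with $y=C(\epsilon\omega+\sqrt a\,n)$. Cauchy–Schwarz gives $|e|^2\le(1+a/2)(|v|^2+2y^2)$. Therefore, using (10),
$$|e|^2/D\le(1-\mu^2/2)|v|^2+2y^2\le B^\circ-\omega^2/2+2y^2.$$
Add $\epsilon z^2\le C\epsilon(\omega^2+an^2)$ and take $N$ large. ∎

### 2.4. Iteration and positive drift

For $\|A\|_\infty<2$ put $\mathbf s_0(A)=(\bar A,0,1)$, which satisfies (5). For $\|A\|_\infty<2M^k$, let $\mathbf s_k(A)$ be the merge of the states $\mathbf s_{k-1}(A_Q)$, where
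$$A_Q(y)=M^{-1}A(x_Q+y/M).$$
Let $F_k(A)=\bar J$ be the mean of the first component of $\mathbf s_k(A)$. Then $F_k$ is smooth and $|F_k|\le C_N$.

Fix $\nu=(i,p)$ and consider the flow
$$A_t^\nu=\exp(t\eta_\nu)\cdot A=\mathrm{Ad}_{\exp t\eta_\nu}A+tb_\nu.$$
Compute $e$ and $B$ for the resulting velocity of $\mathbf s_k(A)$ at $t=0$, with reference $\eta_\nu$. Put
$$\Theta_{k,\nu}(A)=\langle e,b_\nu\rangle-\sqrt\epsilon\,B.$$

The connection $(A_t^\nu)_Q$ differs from $(A_Q)^\nu_{t/M}$ by the constant rotation $\exp(t\eta_\nu(x_Q))$. This rotation fixes $b_\nu$ and commutes with the flow, so it preserves $\Theta_{k-1,\nu}$. Its generator also cancels against the constant term of the reference $M\eta_\nu(x_Q+y/M)=M\eta_\nu(x_Q)+\eta_\nu(y)$. Hence $e_Q$ and $B_Q$ in Lemma 4 are exactly the quantities that define $\Theta_{k-1,\nu}(A_Q)$.

For $k=0$ we have $\langle e,b_\nu\rangle=1$ and $B\le C$. If all $B_Q\le C_1D_Q$, then $B^\circ\le C_1$, and (12) gives $B\le C_1+Ca$. Taking $C_1$ large, we obtain by induction
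$$B\le CD,\qquad|e|\le CD,\qquad\omega+|v|\le C,\qquad|\Theta_{k,\nu}|\le C_N.\tag{20}$$

The third term of (11) has non-negative inner product with $b_\nu=\nabla\eta_\nu$. The error term is $O(\epsilon(\omega^2+a))$. For large $N$, (11) and (12) therefore give
$$\Theta_{k,\nu}(A)\ge\bar D^{-1}\operatorname{avg}\Theta_{k-1,\nu}(A_Q)+q_\nu,\qquad q_\nu=\psi H_\nu-C\sqrt\epsilon\,a.\tag{21}$$
By Lemma 3(iii), (9) and $T^{-8/3}=N^{-48}$,
$$\sum_\nu q_\nu\ge\frac{a-\epsilon\alpha}9-CN^{-4}\alpha-C\sqrt\epsilon\,a\ge\frac a{10}-\frac\alpha{20}.\tag{22}$$
By (9), (13), (16) and (20), the quantities $\bar D^{-1}$, $a$ and $q_\nu$ are $C_N$-Lipschitz along the flow.

We claim that there is $C_N'$ such that, for all $k$, all $\|A\|_\infty\le M^k$ and all $0\le t<1$,
$$\sum_\nu\Theta_{k,\nu}(A_t^\nu)\ge\frac{1+2a}{20}-C_N't,\tag{23}$$
where $a$ is evaluated at $A$. This holds for $k=0$ when $N$ is large.

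For the induction step, apply (21) at $A_t^\nu$. Replace $\bar D^{-1}$ and $q_\nu$ by their values at $A$, at a total cost of $C_Nt$. The induction hypothesis at time $t/M$, together with (22), bounds the left side of (23) below by
$$\frac{1+2\bar a}{20\bar D}+\frac a{10}-\frac\alpha{20}-\Big(\frac{C_N'}M+C_N\Big)t.$$
Since $(1+2\bar a)/\bar D=1+\alpha$, the claim follows with $C_N'=2C_N$.

Because $\langle[\eta_\nu,J],b_\nu\rangle=0$, (20) gives
$$\frac d{dt}\langle F_k(A_t^\nu),b_\nu\rangle=\langle\bar h,b_\nu\rangle\ge\Theta_{k,\nu}(A_t^\nu)-CT^{-1}D(A_t^\nu).$$
For large $N$, the sum over $\nu$ is at least $1/40-C_Nt$, by (23). Now fix $N$, and then fix $t_0>0$ small enough. Integration gives (2) for $F_k$, with $c=t_0/80$, whenever $\|A\|_\infty\le M^k$.

### 2.5. The Lipschitz bounds

Let $A$ move in the domain of $F_k$ with velocity $\dot A=[\eta,A]+b$, where $\eta:I\to\mathfrak g$ is smooth and $b\in L^\infty$. We show that
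$$|\dot F_k|\le C_N\big(\|\eta\|_{H^1}+\|b\|_2\big).\tag{24}$$

Consider an $M$-adic cube $P=x_P+\rho I$ with $\rho=M^{-j}$ and $j\le k$. It carries the state $\mathbf s_{k-j}\big(\rho A(x_P+\rho\,\cdot)\big)$. Let $\eta_P$ be the $L^2(P)$-projection of $\eta$ onto the affine functions. Let $\mathcal B_P$ be the value of $B$ for $\rho^{-1}$ times the velocity of this state, with reference $\rho^{-1}\eta_P(x_P+\rho\,\cdot)$. For the smallest cubes, Poincaré's inequality gives
$$|P|\,\mathcal B_P\le C\int_P\big(|\nabla\eta|^2+|b|^2\big).\tag{25}$$

For a child $Q$ of $P$, put
$$\beta_Q^2=(M/\rho)^2\,|Q|^{-1}\int_Q|\eta_Q-\eta_P|^2.$$
Lemma 4, applied at $P$, uses the reference coming from $\eta_P$ on $Q$, whereas $\mathcal B_Q$ uses $\eta_Q$. By (5), this change affects the seminorm $\sqrt B$ by at most $C_N\sqrt{a_Q}\,\beta_Q$. Since $a_Q\le M^3\bar a$, Cauchy–Schwarz gives
$$B_Q\le(1+\bar a/2)\big(\mathcal B_Q+C_N\beta_Q^2\big).$$
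Thus (12) implies
$$\mathcal B_P\le(1-\alpha_P/2)\operatorname{avg}\mathcal B_Q+Ca_P|\nabla\eta_P|^2+C_N\operatorname{avg}\beta_Q^2.$$
Put $w_P=\prod_{P'\supsetneq P}(1-\alpha_{P'}/2)\le1$ and $\kappa_P=|P|w_Pa_P$. Iterating and using (25),
$$\mathcal B_I\le C\big(\|\nabla\eta\|_2^2+\|b\|_2^2\big)+C\sum_P\kappa_P|\nabla\eta_P|^2+C_N\sum_Q|Q|\beta_Q^2.\tag{26}$$

For the first sum, the bound $\bar a\le2R^2\alpha$ gives
$$\sum_{Q\text{ child of }P}\kappa_Q\le2R^2|P|w_P\alpha_P=4R^2\Big(|P|w_P-\sum_{Q\text{ child of }P}|Q|w_Q\Big).$$
This telescopes to $\sum_{P\subset P_0}\kappa_P\le5R^2|P_0|$ for every cube $P_0$. The martingale Carleson embedding theorem (see [NTV]) then gives
$$\sum_P\kappa_P\Big(|P|^{-1}\int_P|\nabla\eta|\Big)^2\le C_N\|\nabla\eta\|_2^2.$$
By the $L^1$ Poincaré inequality, $|\nabla\eta_P|\le C|P|^{-1}\int_P|\nabla\eta|$. So the first sum in (26) is at most $C_N\|\nabla\eta\|_2^2$.

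For the second sum, let $\eta^{(j)}$ equal $\eta_P$ on each cube $P$ of side $M^{-j}$. Extend $\eta$ boundedly to $H^1(\mathbb R^3)$ and split it at frequency $M^j$. Applying the second-order Poincaré inequality to the low-frequency part gives
$$\|\eta-\eta^{(j)}\|_{L^2(I)}^2\le C\int\min(1,M^{-4j}|\xi|^4)\,|\hat\eta|^2.$$
Since $\sum_jM^{2j}\min(1,M^{-4j}|\xi|^4)\le C|\xi|^2$, we get
$$\sum_Q|Q|\beta_Q^2=\sum_{j=1}^kM^{2j}\|\eta^{(j)}-\eta^{(j-1)}\|_2^2\le C_N\|\eta\|_{H^1}^2.$$
Finally, $\dot F_k=\bar h+\overline{[\eta_I,J]}$ and $|\bar h|\le C_N\sqrt{\mathcal B_I}$. This proves (24).

Let $F$ be the pointwise limit of the $F_k$ on $L^\infty(I,E)$ along a free ultrafilter. Integrate (24) along line segments, and along the paths $\exp(t\eta)\cdot A$, for which $b=\nabla\eta$. Each such path lies in the domain of $F_k$ for all large $k$, and the central component of a $\mathfrak k$-valued $\eta$ acts trivially. We obtain (1) for bounded connections and smooth $\eta$. Section 2.4 gives (2) for bounded connections. By continuity, $F$ extends to $L^2(I,E)$ and both statements hold as claimed. ∎

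## 3. Dimensions one and two

We construct nearly invariant random sections of an associated vector bundle, and then transfer them to the group. The main work takes place on $\mathbb T^2=\mathbb R^2/2\pi\mathbb Z^2$. Write $\mathsf D=-i\nabla$.

**Proposition 5.** *Fix integers $n,r\ge1$, a number $\epsilon>0$, and finitely many maps $f\in C^\infty(\mathbb T^2,U(n))$. There is a probability measure $\mu$ on $C^r(\mathbb T^2,\mathbb C^n)$ with $\|f_*\mu-\mu\|_{TV}<\epsilon$ for each of these $f$. It is a mixture of Gaussian measures whose one-point marginals are non-degenerate.*

We use the following form of the Feldman–Hájek theorem.

**(G)** Let $W$ be white noise on a real Hilbert space and let $O$ be orthogonal. If $\|L-O\|_{HS}+\|h\|\le\delta\le1/2$, then the laws of $LW+h$ and $W$ are within $C\delta$ in total variation.

Indeed, their relative entropy is $\frac12\big(\|h\|^2+\operatorname{tr}(LL^*-1-\log LL^*)\big)\le C\delta^2$, and Pinsker's inequality applies.

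*Proof of Proposition 5.* Constants may depend on $n$, $r$ and the given maps $f$. All Hilbert–Schmidt norms are computed in the Fourier basis.

**Step 1: a nearly invariant rough connection.** For distributions $Y$ with values in $M_n(\mathbb C)^2$, put
$$f\cdot Y=\mathrm{Ad}_fY+a_f,\qquad a_f=(\mathsf Df)f^{-1}.$$
For $\lambda\ge1$, let $\pi$ be the law of $Y=\sigma(\mathsf D)W$, where
$$\sigma(\xi)=\lambda\big(1+\lambda^{-1}\log\langle\xi\rangle\big)^{-3}.$$
The mean value theorem gives, uniformly in $\lambda$,
$$\Big|\frac{\sigma(k)}{\sigma(k+l)}-1\Big|\le\frac{C\langle l\rangle^4}{\langle k\rangle(\lambda+\log\langle k\rangle)}.$$
In dimension two, $\sum_k\langle k\rangle^{-2}(\lambda+\log\langle k\rangle)^{-2}\le C/\lambda$. The Fourier coefficients of $\mathrm{Ad}_f$ and $a_f$ decay rapidly, so
$$\|\sigma(\mathsf D)^{-1}\mathrm{Ad}_f\,\sigma(\mathsf D)-\mathrm{Ad}_f\|_{HS}+\|\sigma(\mathsf D)^{-1}a_f\|_2\le C\lambda^{-1/2}.$$
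By (G), we can fix $\lambda$ so that $\|f_*\pi-\pi\|_{TV}<\epsilon/2$. From now on constants may depend on $\lambda$.

Choose a smooth even function $\varphi$, equal to 1 on $|\xi|\le1$ and supported in $|\xi|\le2$. Put $\Pi_j=\varphi(2^{-j}\mathsf D)$ for $j\ge0$. The sum of $\sigma(k)^2$ over any $C4^j$ lattice points is $O(4^j(1+j)^{-6})$. So the values of $\Pi_jY$ and $\Pi_j\mathrm{Ad}_fY$ have standard deviation $O(2^j(1+j)^{-3})$. By Bernstein's inequality, their suprema are controlled by their values at $C4^j$ points. The Gaussian maximal inequality gives
$$\mathbb E\big(\|\Pi_jY\|_\infty+\|\Pi_j\mathrm{Ad}_fY\|_\infty\big)\le C2^j(1+j)^{-5/2}.$$
For fixed $l$, the difference $\varphi(2^{-j}(k+l))-\varphi(2^{-j}k)$ is $O(2^{-j}|l|)$ and is non-zero for at most $C4^j$ values of $k$. Hence
$$\mathbb E\|[\Pi_j,\mathrm{Ad}_f]Y\|_2\le C(1+j)^{-3}.$$
It follows that, almost surely,
$$\sum_j\Big(\sqrt{1+j}\;2^{-j}\big(\|\Pi_jY\|_\infty+\|\Pi_j\mathrm{Ad}_fY\|_\infty\big)+\|[\Pi_j,\mathrm{Ad}_f]Y\|_2\Big)<\infty.\tag{27}$$

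**Step 2: a nearly covariant smoothing operator.** Fix an even integer $s\ge r+4$. For $\Lambda\ge1$ put
$$P=\langle\mathsf D/\Lambda\rangle^{-s},\qquad\beta(\xi)=\frac{s\,\xi}{\Lambda^2+|\xi|^2}.$$
Write $\approx$ for equality up to an operator whose Hilbert–Schmidt norm tends to zero as $\Lambda\to\infty$. Taylor's formula gives
$$\frac{\langle(k+l)/\Lambda\rangle^s}{\langle k/\Lambda\rangle^s}=1+l\cdot\beta(k)+O\Big(\frac{\langle l\rangle^s}{\Lambda^2+|k|^2}\Big).$$
Since $\sum_k(\Lambda^2+|k|^2)^{-2}\to0$, we have $P^{-1}fP\approx f+(\mathsf Df)\cdot\beta(\mathsf D)$. Likewise $[\beta(\mathsf D),f^{-1}]\approx0$, because $|\nabla\beta|\le C/(\Lambda^2+|\xi|^2)$. Thus
$$P^{-1}fPf^{-1}\approx1+a_f\cdot\beta(\mathsf D).\tag{28}$$

Decompose $\beta=\sum_j\beta_j$, where $\beta_0=\beta\varphi$ and $\beta_j=\beta\,\big(\varphi(2^{-j}\cdot)-\varphi(2^{1-j}\cdot)\big)$. Put $\delta_j=\min(1,4^j/\Lambda^2)$. Then $|\beta_j|\le C\delta_j2^{-j}$ and $|\nabla\beta_j|\le C\delta_j4^{-j}$. For any matrix function $w$, this gives
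$$\|w\,\beta_j(\mathsf D)\|_{HS}\le C\delta_j\|w\|_2,\qquad\|[\beta_j(\mathsf D),f^{-1}]\|_{HS}\le C\delta_j2^{-j}.$$
Define an operator on $L^2(\mathbb T^2,\mathbb C^n)$ by
$$Z(Y)=\sum_j(\Pi_jY)\cdot\beta_j(\mathsf D).$$
The range of the $j$-th summand has frequencies $|k|\le2^{j+2}$, and $\sum_{|k|\le2^{j+2}}|\beta(k)|^2\le C(1+j)$. Therefore
$$\begin{aligned}\|Z(Y)\|+\|\beta(\mathsf D)Z(Y)\|_{HS}&\le C\sum_j\delta_j\sqrt{1+j}\;2^{-j}\|\Pi_jY\|_\infty,\\ \|fZ(Y)f^{-1}-Z(\mathrm{Ad}_fY)\|_{HS}&\le C\sum_j\delta_j\big(\|[\Pi_j,\mathrm{Ad}_f]Y\|_2+2^{-j}\|\Pi_jY\|_\infty\big),\\ \|Z(a_f)-a_f\cdot\beta(\mathsf D)\|_{HS}&\le C\sum_j\delta_j\|\Pi_ja_f-a_f\|_2.\end{aligned}$$
By (27) and dominated convergence, all three bounds tend to zero for almost every $Y$. So does the first with $\mathrm{Ad}_fY$ in place of $Y$. Multiplying (28) on the right by $1+fZ(Y)f^{-1}$, we obtain almost surely
$$P^{-1}fP\,(1+Z(Y))\,f^{-1}\approx1+Z(f\cdot Y),\qquad\|Z(Y)\|+\|Z(f\cdot Y)\|\to0.\tag{29}$$

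**Step 3: the measure.** Let $W'$ be $\mathbb C^n$-valued white noise. If the series defining $Z(Y)$ converges in norm and $\|Z(Y)\|\le1/2$, let $\gamma_Y$ be the law of $P(1+Z(Y))W'$. Otherwise let $\gamma_Y$ be the law of $PW'$.

The operator $P:L^2\to H^{r+2}$ is Hilbert–Schmidt, so $\gamma_Y$ is a Gaussian measure on $C^r$. Its one-point marginals are non-degenerate. By (29) and (G), $\|f_*\gamma_Y-\gamma_{f\cdot Y}\|_{TV}\to0$ for almost every $Y$. For $\mu=\int\gamma_Y\,d\pi(Y)$ and large $\Lambda$ we get
$$\|f_*\mu-\mu\|_{TV}\le\int\|f_*\gamma_Y-\gamma_{f\cdot Y}\|_{TV}\,d\pi+\|f_*\pi-\pi\|_{TV}<\epsilon.\qquad∎$$

*Proof of Theorem 1(b).* Embed $K$ in $U(n)$ and let $\mathcal V$ be the associated Hermitian vector bundle. Fix $r\ge1$ and finitely many elements of $\mathcal G^\infty$.

Choose a finite smooth partition of unity $(\theta_i)$, with supports inside closed discs, half-discs or intervals over which the bundle is trivial. Identify each of these sets with a subset of $\mathbb T^2$. As they are contractible, the local expressions of our gauge transformations extend to smooth maps $\mathbb T^2\to U(n)$.

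Take independent random functions $\phi_i$ from Proposition 5, and form the section $\sum_i\theta_i\phi_i$ of $\mathcal V$. Let $\Phi$ consist of $n+1$ independent copies of it. The number of factors is fixed, so the law of $\Phi$ is as nearly invariant in total variation as we wish.

Almost surely $\Phi$ spans every fibre. To see this, condition on the mixing variables. Pairing with $\Phi$ then defines a $C^1$ Gaussian map from the unit sphere bundle of $\mathcal V$ to $\mathbb C^{n+1}$, with bounded one-point densities. The source has dimension at most $2n+1<2n+2$. By Bulinskaya's lemma [AW, Proposition 6.11], such a map almost surely has no zero.

Let $\mathcal Z$ be the Polish space of everywhere-spanning $(n+1)$-tuples of $C^r$ sections. The group $\mathcal G^r$ acts continuously on it. The formula
$$g=(g\Phi)\Phi^*(\Phi\Phi^*)^{-1}$$
shows that the action is free with closed orbits, and that $g$ depends continuously on $(\Phi,g\Phi)$.

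An equivalence relation on a Polish space has a Borel selector if its classes are closed and saturations of open sets are Borel [K, Theorem 12.16]. Let $\varsigma$ be a Borel selector for the orbits, and define $q(\Phi)\in\mathcal G^r$ by $\Phi=q(\Phi)\varsigma(\Phi)$. Then $q$ is Borel and $q(g\Phi)=g\,q(\Phi)$.

Push our measures forward by $q$ and take a weak\* cluster point. For each finite $r\ge1$ this gives a mean $\mathfrak m_r$ on all bounded Borel functions on $\mathcal G^r$ that is left-invariant under $\mathcal G^\infty$.

For $r\ge k$ or $r\ge s$, this mean induces one on the right uniformly continuous functions on $\mathcal G^k$ or $\mathcal H^s$. Left translation is norm-continuous on these functions, and $\mathcal G^\infty$ is dense. So the induced mean is invariant under the whole group.

Finally, the right uniformity of $\mathcal G^\infty$ is generated by right-invariant metrics inherited from the groups $\mathcal G^r$. Bounded functions that are Lipschitz for one of these metrics are uniformly dense among the bounded right uniformly continuous functions. Each extends uniquely to a continuous function on $\mathcal G^r$ for all large $r$. An ultralimit of the $\mathfrak m_r$ therefore proves amenability of $\mathcal G^\infty$. The same argument with left-invariant metrics proves skew-amenability. ∎

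## 4. Continuous maps

We use the standard permanence properties of amenability [GH]. It holds for abelian groups, and passes to extensions and to continuous homomorphic images. It also holds if every finite subset lies in an amenable subgroup.

Any $f_1,\dots,f_p\in C(X,K)$ lie in the image of the pull-back homomorphism $C(K^p,K)\to C(X,K)$. So we may assume that $X$ is a compact connected submanifold of some $\mathbb R^q$. The component group $[X,K]$ is then nilpotent [W]. It remains to treat the identity component $C(X,K)_0$.

A finite cover of $K$ is the product of a torus and a simply connected group. By homotopy lifting, the induced map on identity components is onto. So we may assume that $K$ is simply connected and non-trivial.

Give $K$ a bi-invariant Riemannian distance $d$. Give the space of paths $\gamma:[0,1]\to K$ with $\gamma(0)=1$ the supremum distance. Let $W_\infty(\nu,\nu')$ be the least $\delta$ for which the measures $\nu,\nu'$ have a coupling at distance at most $\delta$. On a compact metric space, Strassen's theorem [S] says that $W_\infty(\nu,\nu')\le\delta$ if and only if $\nu'(F)\le\nu(F^\delta)$ for all closed $F$. Here $F^\delta$ is the closed $\delta$-neighbourhood of $F$.

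**Lemma 6.** *There is a $W_\infty$-continuous family $(\nu_k)_{k\in K}$ of probability measures on a compact set of paths, such that $\nu_k$ is carried by paths ending at $k$, and conjugation by $c\in K$ maps $\nu_k$ to $\nu_{ckc^{-1}}$.*

*Proof.* Choose $r>0$ so small that closed balls of radius $9r$ are strongly convex. Choose a finite $r$-dense set $\{k_i\}$, and let $B_i$ be the closed $9r$-ball about $k_i$. For $k\in B_i$, choose a path $s_i(k)$ ending at $k$, continuously in $k$.

Let $\Gamma$ be the metric graph with a unit edge $ij$ whenever $0<d(k_i,k_j)\le6r$. For each edge, $B_i\cap B_j$ is contractible, and the based loop space of $K$ is path-connected. So $s_i$ and $s_j$ are homotopic over $B_i\cap B_j$ through paths with the prescribed endpoints.

At the point with parameter $t\in[0,1]$ on the edge $ij$, put
$$h_k=(1-t)\,d(k,k_i)+t\,d(k,k_j)+rt(1-t).$$
Let $\Gamma_k=\{h_k\le3r\}$. If $\Gamma_k$ meets the edge $ij$, then $k\in B_i\cap B_j$. The homotopies therefore define a continuous map $H$ on the compact set $\{(k,z):z\in\Gamma_k\}$, with $H(k,z)$ a path ending at $k$.

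The set $\Gamma_k$ is connected and is the closure of $\{h_k<3r\}$. Indeed, by strict concavity, $h_k$ strictly decreases from any interior point of an edge towards one of its ends. Now choose $i_0$ with $d(k,k_{i_0})\le r$. Every other vertex of $\Gamma_k$ is adjacent to $i_0$, and $h_k\le3r-rt$ along the edge from it to $i_0$.

Let $\rho_k$ be the probability measure on $\Gamma$ with density proportional to $(3r-h_k)_+$. Its support is $\Gamma_k$. We check that $k\mapsto\rho_k$ is $W_\infty$-continuous. Fix $k$ and $\delta>0$. Open $\delta$-balls centred in $\Gamma_k$ have $\rho_k$-measure at least some $b>0$. For $k'$ near $k$, we have $\Gamma_{k'}\subset\Gamma_k^\delta$ and $\|\rho_{k'}-\rho_k\|_{TV}<b$.

Let $F\subset\Gamma_{k'}$ be closed and non-empty. If $\Gamma_k\subset F^{3\delta}$, then $\rho_k(F^{3\delta})=1$. Otherwise connectedness gives a point of $\Gamma_k$ at distance exactly $2\delta$ from $F$, and so
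$$\rho_k(F^{3\delta})\ge\rho_k(F)+b\ge\rho_{k'}(F).$$
Thus $W_\infty(\rho_k,\rho_{k'})\le3\delta$.

The measures $\nu_k^0=H(k,\cdot)_*\rho_k$ are therefore $W_\infty$-continuous in $k$. Put $\nu_k=\int_K(\mathrm{conj}_c)_*\nu^0_{c^{-1}kc}\,dc$. By Strassen's criterion, this averaging preserves the modulus of continuity. ∎

*Proof of Theorem 1(c).* Let $\nu=\int_K\nu_k\,dk$. There is a function $\omega$, with $\omega(\delta)\to0$ as $\delta\to0$, having the following property. Whenever $a,b\in K$ and $d(a,b)\le\delta$, there is a coupling $(\gamma,\gamma')$ of $\nu$ with itself such that
$$\gamma'(1)=a\gamma(1)b^{-1},\qquad\sup_td\big(\gamma'(t),a\gamma(t)b^{-1}\big)\le\omega(\delta).\tag{30}$$
Indeed, given $\gamma(1)=k$, the path $b\gamma b^{-1}$ has law $\nu_{bkb^{-1}}$. Couple it with $\nu_{akb^{-1}}$ by Lemma 6, measurably in $k$, and use the invariance of Haar measure.

Fix $\delta>0$ and finitely many $f\in C(X,K)_0$. For a common integer $n$, each of them has a chain $f=f_0,f_1,\dots,f_n=1$ whose consecutive terms are uniformly within $\delta$.

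For $1\le j\le n$, take the cubical grid of mesh $\rho$ in $\mathbb R^q$ with walls $x_i\in\rho(\mathbb Z+j/n)$. Let $U_j$ be the open $\rho/(2n)$-neighbourhood of its walls. Every point lies in at most $q$ of the sets $U_j$, since each coordinate accounts for at most one $j$. Choose continuous functions $\theta_j:\mathbb R^q\to[0,1]$, equal to 0 on the walls of grid $j$ and to 1 outside $U_j$.

For each $j$ and each cell $Q$ of grid $j$ meeting $X$, take an independent path $\gamma_{j,Q}$ with law $\nu$. Put $g_j(x)=\gamma_{j,Q}(\theta_j(x))$ on $Q\cap X$. Then $g=g_1\cdots g_n$ is a random element of $C(X,K)_0$, and its law depends only on $n$ and $\rho$.

Fix one of the maps $f$. In each cell of grid $j$, apply (30) independently, taking for $a,b$ the values of $f_{j-1},f_j$ at a point of that cell in $X$. If $\rho$ is small enough, we obtain a copy $(g_j')$ of $(g_j)$ such that, for all $x\in X$,
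$$d\big(g_j'(x),\,f_{j-1}(x)g_j(x)f_j(x)^{-1}\big)\le\omega(\delta)1_{U_j}(x)+\delta/n.$$
The product of the maps $f_{j-1}g_jf_j^{-1}$ is $fg$. Hence $g'=g_1'\cdots g_n'$ has the law of $g$, and bi-invariance of the distance gives
$$\sup_xd\big(g'(x),f(x)g(x)\big)\le q\,\omega(\delta)+\delta.$$
Let $\delta\to0$ and let the finite set of maps increase. Any weak\* cluster point of the laws of $g$ is a left-invariant mean on the bounded uniformly continuous functions on $C(X,K)_0$. ∎
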